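\documentclass[12pt,letterpaper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype}
\usepackage[margin=1.08in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[round,authoryear]{natbib}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}
\newcommand{\E}{\mathbb E}\newcommand{\R}{\mathbb R}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\vl}{\underline v}\newcommand{\vh}{\overline v}
\newcommand{\ha}{\hat\alpha}\newcommand{\hb}{\hat\beta}
\newcommand{\eps}{\varepsilon}

\title{The Exact Value of a Reputation under Imperfect Monitoring}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
A long-lived firm, which may be a commitment type, faces short-lived customers who observe noisy signals of its actions. The classical reputation theorem places a patient firm's payoff between the commitment payoff and the mixed Stackelberg payoff. I show that both bounds are typically slack, and I compute the limit. The calculation uses a one-period program in which continuation rewards are constrained by a multiple of the log-likelihood ratio of the two types. Maximising its lowest and highest values over that multiple gives new bounds for every game with full-support, identifying signals. Under monotonicity and regularity conditions, which every product-choice game satisfies, the set of Nash equilibrium payoffs converges to the interval between these bounds at every prior. In the product-choice game, every equilibrium gives a patient firm strictly more than its pure Stackelberg payoff. With a constant cost of quality and very noisy binary signals, every equilibrium gives it approximately the midpoint of the classical bounds.
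\end{abstract}
\clearpage

\section{Introduction}\label{sec:intro}

A firm whose quality is seen through noisy signals can cheat without being exposed at once. Cheating costs it some reputation, and customers allow for it when they decide whether to buy. I ask how much a patient firm earns in this situation, and what its earnings imply for the quality it supplies.

\citet{LSL} study the amount of quality that reputation sustains when the firm is impatient and its cost is close to the level at which quality disappears. For a patient firm, the standard answer is the theorem of \citet{FL92}. The firm earns at least the payoff $v_C$ from imitating its commitment type and at most the payoff $v_M$ from committing to the best mixed action. These bounds are close when the commitment type happens to play a nearly optimal mixture. They can be far apart for the type most used in applications, one that always supplies high quality. To my knowledge, the location of equilibrium payoffs between them has remained unknown even in the textbook product-choice game.

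The first result replaces the classical bounds with two numbers $\vl$ and $\vh$ computed from the stage game. A parameter $K$ prices the log-odds of the commitment type. At each $K$, one finds the lowest and highest payoffs that can be enforced when continuation rewards are constrained by $K$ times the change in log-odds. Both values are then maximised over $K$. Theorem~\ref{thm:bounds} shows that limit payoffs lie in $[\vl,\vh]$. Corollary~\ref{cor:strict} shows that $\vl>v_C$ and $\vh<v_M$ under weak conditions.

The main result, Theorem~\ref{thm:limit}, is that the new bounds are exact. If reputation is never a liability and a regularity condition holds, the set of equilibrium payoffs converges to $[\vl,\vh]$. With two qualities, $\vh$ solves the Stackelberg problem after one change: the probability of cheating is replaced by the smaller probability at which reputation has no drift (Theorem~\ref{thm:binary}).

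An example shows the magnitudes. Trust is worth $2$ to the firm and quality costs $1$. Customers trust when quality has probability at least $1/2$, and a binary signal is correct with probability $3/4$. Without a commitment type the limit payoff set is $[0,1/2]$. With a high-quality type the classical bounds are $[1,3/2]$. The actual limit is
\begin{equation}\label{eq:example}
 \left[\frac{2\log(3/2)}{\log\{(\sqrt{33}-3)/2\}}-\frac32,\ \ \frac52-\log_34\right]\approx[1.062,\ 1.238].
\end{equation}
This interval shrinks to $1$ as the signal becomes perfect and to $5/4$ as it becomes uninformative. A patient firm thus prefers very noisy monitoring to very accurate monitoring, whichever equilibria are played.

The argument rests on a change of scale. Over the horizon that matters to the firm, log-odds move by an amount of order $1/(1-\delta)$. On that scale the boundaries of the payoff set obey first-order differential inequalities, and all interior priors collapse to one point. The main difficulty is attainment. Enforcing the best payoff requires access to lower continuation payoffs, and conversely, so the two boundaries must be constructed together.

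Section~\ref{sec:lit} discusses earlier work. Sections~\ref{sec:model} and~\ref{sec:bench} set out the game and the one-period program. Section~\ref{sec:limit} states the general results, and Section~\ref{sec:binary} applies them to binary quality. Section~\ref{sec:interp} interprets them and gives an upper bound for the stale-price model of \citet{LSL}. Section~\ref{sec:concl} concludes. All proofs are in Appendices~A--E.

\section{Related literature}\label{sec:lit}

The paper connects the theory of reputation with recursive methods for repeated games.

Commitment types originate with \citet{KW82} and \citet{MR82}. \citet{FL89,FL92} derive the payoff bounds, and \citet{Gossner} obtains them from relative entropy. The bounds meet when the set of types is rich enough, and they are then the exact limit. I fix one type and study the case in which they differ. Relative entropy again measures the cost of departing from that type, but here it is combined with the firm's incentive constraints. \citet{CMS} show that reputations eventually disappear under imperfect monitoring. Their result concerns the distant future at a fixed discount factor and does not determine discounted payoffs.

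The one-period program extends that of \citet{FL94}, which is the case $K=0$ without a commitment type. The recursion follows \citet{APS}. \citet{HSTV} extend the Fudenberg--Levine program to stochastic games with finitely many states. In a reputation game the state is a belief that eventually leaves every compact interior set, so their method does not apply. My comparison with smooth test functions borrows from the analysis of monotone approximation schemes in \citet{BS}.

The closest exact results concern other environments. \citet{FS} characterise payoffs at a fixed discount rate through differential equations when time is continuous and signals are Brownian. \citet{Pei21} computes the highest limit payoff in a trust game with privately known costs and no commitment type. The idea that a patient player earns a rent while its type is revealed slowly is central to his construction as well as mine. \citet{LiPei} characterise action frequencies under perfect monitoring. There the limit payoff in the product-choice game is $v_C$, and high quality can have frequency one. Both conclusions fail under full-support noise. \citet{DK} solve a finite-horizon entry game with observed actions and exogenous news about the type.

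Finally, \citet{Pei23} and \citet{LSL} study customers who learn from earlier purchases. Purchases can cease to be informative, which places these models outside my exact characterisation. Proposition~\ref{prop:stale} shows that the upper-bound argument nevertheless applies to the latter model.

\section{The model}\label{sec:model}
\subsection{The firm and its customers}

Time is discrete. A firm with a finite action set $X$ has a persistent type. With probability $\mu_0\in(0,1)$ it is committed to the action $\ha\in\Delta(X)$, pure or mixed. Otherwise it is strategic and maximises the expectation of $(1-\delta)\sum_t\delta^tu(x_t,\beta_t)$.

Each period begins with a public lottery. The firm then chooses $x$, and short-lived customers simultaneously make a response $\beta$ in a compact convex set $\mathcal B\subset\R^n$. If they expect the action $\lambda\in\Delta(X)$, their response lies in $B(\lambda)$. The correspondence $B$ has a closed graph and nonempty convex values. In a finite stage game, $\beta$ is a mixed action and $B$ is the best-reply correspondence. Alternatively, $\beta$ may be a revenue that depends continuously on expected quality.

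A signal $y$ in a finite set $Y$ is then drawn from $\pi(x,\beta)\in\Delta(Y)$. Both $u$ and $\pi$ are affine in $\beta$ and are extended linearly to mixed actions.

\begin{assumption}\label{as:mon}
Every signal has positive probability under every $(x,\beta)$. For each $\beta$, the equality $\pi(\alpha,\beta)=\pi(\ha,\beta)$ implies $\alpha=\ha$. The response to the commitment action is unique: $B(\ha)=\{\hb\}$.
\end{assumption}

This assumption is maintained except in Proposition~\ref{prop:stale}.

\subsection{Public information and reputation}

Customers observe past signals and lotteries.\footnote{If signals do not depend on $\beta$, revealing past customers' actions changes nothing, because these actions are further public lotteries.} Let $\mu$ be their probability of the commitment type and $\alpha$ the expected action of the strategic type. Call $(\alpha,\beta)$ \emph{$\mu$-admissible} if $\beta\in B(\mu\ha+(1-\mu)\alpha)$. After signal $y$, the log-odds $z=\log\{\mu/(1-\mu)\}$ increase by
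\[
 \ell_{\alpha,\beta}(y)=\log\frac{\pi(y\mid\ha,\beta)}{\pi(y\mid\alpha,\beta)}.
\]
I usually omit the subscripts. Full support gives a common bound $|\ell|\le\bar\ell$. Under the strategic type, the expected fall in log-odds is the relative entropy
\[
 d(\alpha,\beta)=-\pi(\alpha,\beta)\cdot\ell=\KL\big(\pi(\alpha,\beta)\,\|\,\pi(\ha,\beta)\big).
\]

\subsection{Values and equilibrium}

In a Nash equilibrium, the strategic type maximises its payoff and, almost surely, customers respond to the conditional distribution of the current action. No Markov restriction is imposed. Write $E_\delta(\mu_0)$ for the set of the strategic type's equilibrium payoffs. By Lemma~\ref{lem:aps}, it is a nonempty compact interval and is unchanged if sequential rationality is required after every history. The classical bounds are
\[
 v_C=u(\ha,\hb),\qquad v_M=\max\{u(\alpha,\beta):\beta\in B(\alpha)\}.
\]

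\section{The one-period benchmark}\label{sec:bench}

A reward vector $g\in\R^Y$ \emph{enforces} $(\alpha,\beta)$ with \emph{score} $\sigma$ if
\begin{equation}\label{eq:enf}
 u(x,\beta)+\pi(x,\beta)\cdot g\le\sigma\quad\text{for all }x,\quad\text{with equality if }\alpha(x)>0.
\end{equation}
For $\mu\in[0,1]$ and $K\ge0$, optimise over $\mu$-admissible profiles and the rewards that enforce them:
\begin{equation}\label{eq:H}
 H^+(\mu,K)=\max\{\sigma:g\le K\ell\},\qquad H^-(\mu,K)=\min\{\sigma:g\ge K\ell\}.
\end{equation}
For a given profile these are linear programs. To interpret them, suppose that the highest equilibrium payoff rises by $K$ stage payoffs per unit of log-odds. After signal $y$, no continuation can then improve on it by more than $K\ell(y)$. The second program treats the lowest payoff in the same way. Put
\[
 \Gamma(\beta,K)=\max_\alpha\{u(\alpha,\beta)-Kd(\alpha,\beta)\},\qquad G(K)=\Gamma(\hb,K).
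\]
The nonincreasing function $G$ is the payoff of a firm that always receives $\hb$ and pays $K$ for each unit of reputation that it spends.

\begin{lemma}\label{lem:scores}
\begin{enumerate}[label=(\roman*)]
\item The extrema in \eqref{eq:H} are attained and satisfy $H^-\le H^+$. Both are $\bar\ell$-Lipschitz in $K$. Uniformly for bounded $K$, optimal rewards are bounded and $\limsup_{\mu\downarrow0}H^+(\mu,K)\le H^+(0,K)$.
\item As $K\to\infty$, $H^\pm(\mu,K)\to v_C$ uniformly in $\mu$.
\item As $\mu\to1$, $H^\pm(\mu,K)\to H^\pm(1,K)=G(K)$ uniformly for bounded $K$.
\end{enumerate}
\end{lemma}

Define $h^+(K)=H^+(0,K)$ and $h^-(K)=\inf_{0<\mu\le1}H^-(\mu,K)$. By the lemma, these functions are Lipschitz, satisfy $h^-\le h^+$, and tend to $v_C$. The two numbers of interest are
\begin{equation}\label{eq:ends}
 \vl=\sup_{K\ge0}h^-(K),\qquad \vh=\sup_{K\ge0}h^+(K).
\end{equation}

\section{The limit of equilibrium payoffs}\label{sec:limit}
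\subsection{Bounds for every game}

\begin{theorem}\label{thm:bounds}
For every $\mu_0\in(0,1)$,
\[
 v_C\le\vl\le\liminf_{\delta\to1}\min E_\delta(\mu_0)\le\limsup_{\delta\to1}\max E_\delta(\mu_0)\le\vh\le v_M.
\]
\end{theorem}

\begin{corollary}\label{cor:strict}
\begin{enumerate}[label=(\roman*)]
\item If $B(\lambda)=\{\hb\}$ near $\ha$, and $\ha$ is not a best reply to $\hb$, then $\vl>v_C$.
\item If $v_M>v_C$, and no profile attaining $v_M$ is a Nash equilibrium of the stage game, then $\vh<v_M$.
\end{enumerate}
\end{corollary}

In a finite stage game, the first hypothesis of (i) follows from Assumption~\ref{as:mon}. The classical lower bound is therefore never tight in such a game unless the commitment outcome is already a static equilibrium. A small departure from $\ha$ yields a first-order gain and has only a second-order cost in reputation.

\subsection{The exact limit}

Attainment uses two further conditions, both stated in terms of the one-period program.

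\begin{assumption}\label{as:mono}
For every $K\ge0$, both $H^+(\mu,K)$ and $H^-(\mu,K)$ are nondecreasing in $\mu$.
\end{assumption}

\begin{assumption}\label{as:reg}
At least one of the following holds:
\begin{enumerate}[label=(\alph*)]
\item $h^-(0)<h^+(0)$;
\item for some $w_1\in(h^+(0),v_C)$, the set $\{K:h^+(K)\ge w_1\}$ is an interval.
\end{enumerate}
\end{assumption}

Assumption~\ref{as:mono} says that reputation is never a liability. Condition (a) is the analogue of full dimensionality: some range of payoffs remains enforceable when reputation is negligible. Condition (b) covers games in which monitoring is too poor for that.

\begin{theorem}\label{thm:limit}
Under Assumptions~\ref{as:mono} and~\ref{as:reg}, for every $\mu_0\in(0,1)$,
\[
 E_\delta(\mu_0)\longrightarrow[\vl,\vh]\qquad\text{in the Hausdorff metric as }\delta\to1.
\]
\end{theorem}

The proof works with the state $s=rz$, where $r=(1-\delta)/\delta$. As $\delta\to1$, the belief tends to zero at each $s<0$ and to one at each $s>0$, while every fixed prior tends to $s=0$. A boundary of the payoff set that has slope $K$ at some $s<0$ has height approximately $h^+(K)$ or $h^-(K)$ there. The upper boundary can keep rising with $s$ until no slope supports its height. The lower boundary is forced to keep rising while some slope excludes lower payoffs. This is why both endpoints in \eqref{eq:ends} are suprema. Appendix~\ref{app:limit} constructs the two boundaries and keeps them apart wherever one is needed to enforce the other.

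Monotonicity follows from familiar primitive conditions. When $X=\{0,1\}$, I identify a mixed action with the probability of $x=1$.

\begin{proposition}\label{prop:mono}
Suppose that signals do not depend on $\beta$. Assumption~\ref{as:mono} holds in either of the following cases.
\begin{enumerate}[label=(\roman*)]
\item Payoffs have the form $u(x,\beta)=R(\beta)-c(x)$, and the maximum and minimum of $R$ on $B(\lambda)$ weakly increase as $\lambda$ moves along any segment towards $\ha$.
\item $X=\{0,1\}$, $\ha=1$, and $u(x,\beta)\le u(x,\beta')$ for both $x$ whenever $\beta\in B(\lambda)$, $\beta'\in B(\lambda')$ and $\lambda<\lambda'$.
\end{enumerate}
\end{proposition}

\section{Binary quality and its provision}\label{sec:binary}

Throughout this section $X=\{0,1\}$ and $\ha=1$. Quality is costly, so $u(0,\beta)>u(1,\beta)$. The signal distributions $\pi_0$ and $\pi_1$ do not depend on $\beta$. Write $\pi_a=a\pi_1+(1-a)\pi_0$ and $\ell_a=\log(\pi_1/\pi_a)$.

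\subsection{The highest payoff}

For $0<a<1$, define
\begin{equation}\label{eq:omega}
 \omega(a)=\frac{\pi_1\cdot\ell_a}{(\pi_1-\pi_0)\cdot\ell_a}\in(0,1-a),
\end{equation}
and set $\omega(0)=1$, $\omega(1)=0$. If customers expect the strategic type to supply quality with probability $a$, a firm that cheats with probability $\omega(a)$ keeps its expected log-odds constant.

\begin{theorem}\label{thm:binary}
With binary quality,
\[
 \vh=\max_{a\in[0,1],\ \beta\in B(a)}\big\{(1-\omega(a))\,u(1,\beta)+\omega(a)\,u(0,\beta)\big\}.
\]
\end{theorem}

Replacing $\omega(a)$ by $1-a$ gives $v_M$, and replacing it by zero gives the payoff from always supplying quality. The monitoring technology affects $\vh$ only through $\omega$.

\subsection{The product-choice game}

In a \emph{product-choice game}, $\beta\in[0,1]$ is the probability of trust. For some $a^*\in(0,1)$, customers trust if $\lambda>a^*$, do not trust if $\lambda<a^*$, and are indifferent at $a^*$. Payoffs satisfy $u(x,1)>u(x,0)$ and $u(1,1)>u(0,0)$. The signal set is any finite set. Let $\bar a>1$ be the largest real number $a$ for which $\pi_a\ge0$, and put $j=\pi_{\bar a}\cdot\ell_{a^*}$.

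\begin{theorem}\label{thm:pc}
Every product-choice game satisfies Assumptions~\ref{as:mono} and~\ref{as:reg}. If $u(x,\beta)=R\beta-cx$ with $R>c>0$, then
\[
 \vh=R-c+c\,\omega(a^*),\qquad \vl=G(K_*),
\]
where $K_*$ is the unique solution of $G(K)=Kj-c\bar a$. Moreover, $v_C<\vl<\vh<v_M$.
\end{theorem}

For the example in the introduction, $\bar a=3/2$ and $j=\log(3/2)$. On the relevant range, $G(K)=5/2+K\log(1/4+3e^{-2/K}/4)$. The equation for $K_*$ becomes $6\xi^2=3\xi+1$ with $\xi=e^{-2/K}$, which gives \eqref{eq:example}.

\begin{corollary}\label{cor:quality}
Consider the constant-cost game of Theorem~\ref{thm:pc}.
\begin{enumerate}[label=(\roman*)]
\item Along any sequence of equilibria with $\delta\to1$, every limit point $F$ of the strategic type's discounted quality frequency $(1-\delta)\E\sum_t\delta^tx_t$ satisfies
\[
 0<\frac{a^*\vl}{R-ca^*}\le F\le\frac{R-\vl}{c}<1.
\]
\item Let the signal be binary and correct with probability $q$. Both $\vl$ and $\vh$ tend to $v_C$ as $q\uparrow1$, and to $(v_C+v_M)/2$ as $q\downarrow1/2$.
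\end{enumerate}
\end{corollary}

In (ii), the signal is held fixed while $\delta\to1$, and only then varied. I do not claim that the frequency bounds in (i) are sharp.

\section{Economic interpretation}\label{sec:interp}
\subsection{The source of the premium}

A payoff above $v_C$ is financed by a steady loss of reputation. By compactness and Assumption~\ref{as:mon}, for each $\eps>0$ there is an $M$ such that $u\le v_C+\eps+Md$ at every admissible profile. Thus, whenever $\vl>v_C$, the discounted average of $d$ is bounded away from zero in every equilibrium of a patient firm. Over a horizon of order $1/(1-\delta)$, expected log-odds fall by an amount of that same order.

Reputation can provide incentives even when the probability of commitment is tiny. Customers need not expect to be facing the commitment type. It is enough that good signals postpone the loss of trust, because this makes the strategic type willing to supply quality with the probability that they require.

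\subsection{Purchases and stale prices}

In \citet{LSL}, time is continuous and the discount rate is $\rho$. Customers arrive at rate $\nu$, and the price $p$ is revised within a finite menu of positive prices at rate $\kappa$. Quality costs $c>0$. A customer who assigns probability $\lambda=\mu+(1-\mu)a$ to high quality buys with probability $A_H(\lambda,p)$ or $A_L(\lambda,p)$, according to actual quality. These functions are continuous with values in $(0,1)$. Their difference $D$ is positive for $0<\lambda<1$ and zero at the endpoints, so Assumption~\ref{as:mon} fails.

Only purchases are informative. Put $A_S=A_L+aD$ and $\ell=\log(A_H/A_S)$, and let $g=V(z+\ell,p)-V(z,p)$ be the strategic type's gain from a purchase. In a stationary equilibrium its value $V$ is bounded and satisfies
\begin{equation}\label{eq:hjb}
 \rho V=\nu\{pA_S-ca+A_Sg-(A_H-A_S)V_z\}+\kappa\{\bar V-V\},
\end{equation}
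where $\bar V$ is an average of $V(z,\cdot)$ over reset prices. I take $V$ to be locally absolutely continuous in $z$, with \eqref{eq:hjb} holding almost everywhere, as in their construction. Obedience requires $a<1$, and $D(p+g)=c$ whenever $a>0$. Let $m=(A_H-A_S)/\ell\in[A_S,A_H]$ and define
\[
 f(a,\lambda,p)=pA_S-ca-(m-A_S)\,[c/D-p]_+.
\]
This function extends continuously to all $(a,\lambda)\in[0,1]^2$, because $(m-A_S)/(A_H-A_S)\to1/2$ as the denominator vanishes.

\begin{proposition}\label{prop:stale}
For every revision rate, initial state with $0<\mu_0<1$, and selection of stationary equilibria,
\[
 \limsup_{\rho\to0}\frac\rho\nu V\le v_P:=\max_p\max\Big\{pA_L(0,p),\ \max_{a\in[0,1]}f(a,a,p)\Big\}.
\]
\end{proposition}

The bound depends neither on $\kappa$ nor on the rule that selects reset prices. It is the profit from the best price and quality mixture, less an explicit charge for the reputation spent in providing incentives. I have not shown that it is attained.

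\section{Conclusion}\label{sec:concl}

The value of a reputation under imperfect monitoring can be computed from the stage game by attaching a price to log-odds. The resulting bounds hold for all games with full-support, identifying signals, and they are the exact limit under monotonicity and regularity. In the product-choice game, they show that the commitment payoff understates what a patient firm earns in every equilibrium, while the mixed Stackelberg payoff overstates it.

The analysis has one commitment type. With several types, the price of reputation would become a vector. Without monotonicity, the limit may also depend on incentives at intermediate beliefs. The exact limit in these cases, and under purchase-only monitoring, remains open.

\appendix

\section{Properties of the scores}\label{app:scores}

This appendix proves Lemma~\ref{lem:scores}. Write $\|u\|=\max|u|$, and note that $|\Gamma|\le\|u\|$. If $g$ enforces $(\alpha,\beta)$ with score $\sigma$, then $\sigma\ge u(\alpha',\beta)+\pi(\alpha',\beta)\cdot g$ for all $\alpha'$, with equality at $\alpha'=\alpha$. Hence
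\begin{align}
 g\le K\ell&\ \Longrightarrow\ \sigma\le u(\alpha,\beta)-Kd(\alpha,\beta)\le\Gamma(\beta,K),\label{eq:up}\\
 g\ge K\ell&\ \Longrightarrow\ \sigma\ge u(\alpha',\beta)-Kd(\alpha',\beta)+K\,\KL\big(\pi(\alpha',\beta)\,\|\,\pi(\alpha,\beta)\big)\label{eq:low}
\end{align}
for every $\alpha'$. In particular, $g\ge K\ell$ implies $\sigma\ge\Gamma(\beta,K)$.

For (i), map $(\alpha,\beta)$ to the product of the firm's mixed best replies to $(\beta,K\ell_{\alpha,\beta})$ and the set $B(\mu\ha+(1-\mu)\alpha)$. Kakutani's theorem gives an admissible profile enforced by $g=K\ell$, with score $\Gamma(\beta,K)$. It is feasible in both programs. Together with \eqref{eq:up} and \eqref{eq:low}, this gives $-\|u\|\le H^-\le H^+\le\|u\|$.

If $|\sigma|\le\|u\|$, then $|\pi(\alpha,\beta)\cdot g|\le2\|u\|$. Each program bounds $g$ on one side, so full support bounds $|g|$ by a constant times $1+K$. The constraints are closed in $(\mu,\alpha,\beta,g,\sigma)$. The extrema are therefore attained, and $H^+$ is upper semicontinuous in $\mu$. Adding a constant to $g$ adds that constant to the score, which proves the Lipschitz bound. That bound makes the semicontinuity uniform for bounded $K$.

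For (ii), take optimal profiles along any sequence $(\mu_n,K_n)$ with $K_n\to\infty$. For $H^+$, inequality \eqref{eq:up} gives $K_nd(\alpha_n,\beta_n)\le2\|u\|$. For $H^-$, inequality \eqref{eq:low} with $\alpha'=\ha$ gives the same bound for the reversed relative entropy. In both cases Assumption~\ref{as:mon} and compactness imply $\alpha_n\to\ha$, and hence $\beta_n\to\hb$. The same inequalities then give $\limsup H^+\le v_C\le\liminf H^-$.

For (iii), both $H^+$ and $H^-$ lie between the minimum and maximum of $\Gamma(\beta,K)$ over $\mu$-admissible responses. These responses converge uniformly to $\hb$ as $\mu\to1$, and $\Gamma$ is continuous. \qed

\section{Recursion and comparison}\label{app:rec}

Put $r=(1-\delta)/\delta$ and $s=rz$. The belief at state $s$ is $\mu_r(s)=1/(1+e^{-s/r})$, and signal $y$ moves the state to $s+r\ell(y)$.

\subsection{The equilibrium correspondence}

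A correspondence $W$ from $\R$ to $\R$ \emph{generates} $v$ at $s$ if there are a $\mu_r(s)$-admissible profile and continuations $w(y)\in W(s+r\ell(y))$ such that
\[
 (1-\delta)u(x,\beta)+\delta\,\pi(x,\beta)\cdot w\le v\quad\text{for all }x,\quad\text{with equality if }\alpha(x)>0.
\]
Let $TW(s)$ be the convex hull of the generated payoffs. Fix any $N\ge\|u\|$, and set $W_0\equiv[-N,N]$ and $W_{n+1}=TW_n$.

\begin{lemma}\label{lem:aps}
If $W$ has a closed graph and nonempty convex values in $[-N,N]$, so does $TW$. The sets $W_n(s)$ decrease to $E_\delta(\mu_r(s))$. Each payoff in this set is attained by an equilibrium that is sequentially rational after every history.
\end{lemma}
\begin{proof}
Map $(\alpha,\beta,w)$ to the product of the firm's best replies to $(\beta,w)$, the set $B(\mu_r(s)\ha+(1-\mu_r(s))\alpha)$, and the sets $W(s+r\ell_{\alpha,\beta}(y))$. Kakutani's theorem gives a generated payoff. Compactness shows that generated payoffs, and their convex hulls, have a closed graph. Since $T$ is monotone and $W_1\subseteq W_0$, the $W_n$ decrease to a correspondence $W_\infty$ with nonempty compact convex values.

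Each endpoint of $W_\infty(s)$ is a limit of endpoints of $W_{n+1}(s)$, which are generated by $W_n$. Passing to a convergent subsequence of the generating data shows that it is generated by $W_\infty$. Given a promised payoff in $W_\infty(s)$, use the lottery to choose between the two endpoints, play the generating profile, and promise its continuations. Only countably many pairs of states and promises arise, so these strategies are measurable. They deliver the promises, and the one-shot deviation principle gives sequential rationality.

Conversely, take a Nash equilibrium. Customers condition only on the public history, so the firm's optimal continuation value and its optimal actions depend only on that history. Let $\alpha$ be the law of the strategic type's action given the public history. By full support, all strategies induce equivalent laws on finite public histories. At almost every history, therefore, $\alpha$ is supported on optimal actions, $(\alpha,\beta)$ is admissible, and the state moves by $r\ell(y)$. Averaging over the lottery and using induction on $n$ shows that continuation values lie almost surely in $W_n(s)$.
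\end{proof}

\subsection{Floors and ceilings}

Fix constants $M$ and $C$. A \emph{floor} is an $M$-Lipschitz function $\Phi$ on $\R$ that is bounded above, together with slopes $K_\Phi(s)\in[0,M]$ such that
\[
 \Phi(s+t)\ge\Phi(s)+K_\Phi(s)t-Ct^2\quad\text{for all }s,t.
\]
A \emph{ceiling} is an $M$-Lipschitz function $\Psi$ that is bounded below, with slopes $K_\Psi(s)\in[0,M]$ such that $\Psi(s+t)\le\Psi(s)+K_\Psi(s)t+Ct^2$. For $\eps>0$, consider the following conditions at $s$:
\begin{align*}
 \text{(F1)}&\quad H^-(\mu_r(s),K_\Phi(s))\ge\Phi(s)+\eps;\\
 \text{(F2)}&\quad H^+(\mu_r(s),K_\Phi(s))\ge\Phi(s)+\eps\quad\text{and}\quad\Phi(s)\ge\Psi(s)+\eps;\\
 \text{(C1)}&\quad H^+(\mu_r(s),K_\Psi(s))\le\Psi(s)-\eps;\\
 \text{(C2)}&\quad H^-(\mu_r(s),K_\Psi(s))\le\Psi(s)-\eps\quad\text{and}\quad\Phi(s)\ge\Psi(s)+\eps.
\end{align*}
Conditions (F1) and (C1) concern every enforceable profile. Conditions (F2) and (C2) concern one chosen profile, and require room for its rewards.

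\begin{lemma}\label{lem:comp}
There is $r_0>0$, depending only on $M$, $C$, $\eps$ and the stage game, such that the following hold for $r<r_0$.
\begin{enumerate}[label=(\roman*)]
\item If (F1) holds everywhere, then $\min E_\delta(\mu_r(s))\ge\Phi(s)$ for all $s$. If (C1) holds everywhere, then $\max E_\delta(\mu_r(s))\le\Psi(s)$ for all $s$.
\item If every $s$ satisfies one of (F1), (F2) and one of (C1), (C2), then $\max E_\delta(\mu_r(s))\ge\Phi(s)$ and $\min E_\delta(\mu_r(s))\le\Psi(s)$ for all $s$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\bar g$ bound the optimal rewards for $K\le M$. Choose $r_0$ so that $Cr_0\bar\ell^2\le\eps$ and $r_0(\bar g+\eps+M\bar\ell)\le\eps$. I give the arguments for floors. Those for ceilings reverse the inequalities.

Suppose that (F1) holds at $s$, and that $v$ is generated with $w(y)\ge\Phi(s+r\ell(y))-e$ for some $e\ge0$. Then $g=(w-\Phi(s)+e)/r+\eps$ enforces the same profile, and $g\ge K_\Phi(s)\ell$. Its score $\sigma$ is thus at least $\Phi(s)+\eps$. Since $\delta r=1-\delta$,
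\begin{equation}\label{eq:step}
 v=\delta(\Phi(s)-e)+(1-\delta)(\sigma-\eps)\ge\Phi(s)-\delta e.
\end{equation}
By induction, $\min W_n\ge\Phi-\delta^ne_0$ with $e_0=N+\max\{0,\sup\Phi\}$. This proves (i).

For (ii), take $N\ge\max\{\sup\Phi,-\inf\Psi\}$. I show by induction that $\max W_n\ge\Phi$ and $\min W_n\le\Psi$ everywhere. This is true for $n=0$. Assume it for $n$.

If (F1) holds at $s$, consider the correspondence $W_n\cap[\Phi,\infty)$. It has a closed graph and nonempty convex values, so it generates some payoff at $s$. By \eqref{eq:step} with $e=0$, that payoff is at least $\Phi(s)$.

If (F2) holds at $s$, take $(\alpha,\beta,g)$ attaining $H^+(\mu_r(s),K_\Phi(s))$, and put $w(y)=\Phi(s)+r(g(y)-\eps)$. The choice of $r_0$ gives
\[
 \Psi(s+r\ell(y))\le w(y)\le\Phi(s+r\ell(y)).
\]
The induction hypothesis and convexity imply $w(y)\in W_n(s+r\ell(y))$. The generated payoff is $\delta\Phi(s)+(1-\delta)(H^+-\eps)\ge\Phi(s)$. In either case, $\max W_{n+1}(s)\ge\Phi(s)$. The same argument gives $\min W_{n+1}(s)\le\Psi(s)$, and Lemma~\ref{lem:aps} completes the proof.
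\end{proof}

\section{Proofs of the limit theorems}\label{app:limit}

For fixed $\eta>0$, the belief $\mu_r(s)$ tends uniformly to zero on $s\le-\eta$ and to one on $s\ge\eta$ as $r\to0$. The initial state tends to zero. Every floor and ceiling below is chosen before $r$.

\subsection{The bounds and their strictness}

\begin{proof}[Proof of Theorem~\ref{thm:bounds}]
The two outer inequalities follow from Lemma~\ref{lem:scores}(ii) and \eqref{eq:up}. Fix $\eps,\eta>0$.

Choose $M$ with $H^+(\mu,M)\le v_C+\eps$ for all $\mu$. Let $\Psi=\vh+2\eps$ on $s\le-2\eta$. Let its derivative rise linearly from $0$ to $M$ on $[-2\eta,-\eta]$ and equal $M$ thereafter. For $s\le-\eta$ and small $r$, Lemma~\ref{lem:scores}(i) gives $H^+\le\vh+\eps$. For $s\ge-\eta$, the choice of $M$ gives the same bound. Thus (C1) holds everywhere, and
\[
 \limsup_{\delta\to1}\max E_\delta(\mu_0)\le\Psi(0)\le\vh+2\eps+2M\eta.
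\]

Next fix $K\ge0$. Let $\Phi$ have slope $K$ on $s\le\eta$, falling linearly to zero on $[\eta,2\eta]$, and let $\Phi=h^-(K)-2\eps$ thereafter. For $s\le\eta$, the definition of $h^-$ gives $H^-\ge h^-(K)$. For $s\ge\eta$ and small $r$, Lemma~\ref{lem:scores}(iii) gives
\[
 H^-\ge G(\Phi'(s))-\eps\ge G(K)-\eps\ge h^-(K)-\eps.
\]
Thus (F1) holds everywhere, and $\liminf\min E_\delta(\mu_0)\ge h^-(K)-2\eps-2K\eta$. Let $\eta$ and then $\eps$ tend to zero in both estimates, and take the supremum over $K$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:strict}]
For (i), the proof of Lemma~\ref{lem:scores}(ii) shows that, for large $K$ and all $\mu$, a profile attaining $H^-$ has $\alpha$ close to $\ha$. Its response is then $\hb$, so $h^-(K)\ge G(K)$ by \eqref{eq:low}. Shifting weight $t$ from $\ha$ to a better reply raises $u$ by a positive multiple of $t$, whereas $d=O(t^2)$. Hence $G(K)>v_C$.

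For (ii), suppose that $\vh=v_M>v_C$. The supremum of $h^+$ is then attained at a finite $K$. Equality in \eqref{eq:up} forces $u(\alpha,\beta)=v_M$, $g=K\ell$ and $Kd=0$. Thus $g=0$, and $(\alpha,\beta)$ is a static equilibrium, contrary to the hypothesis.
\end{proof}

\subsection{Two separated curves}

The rest of this appendix proves Theorem~\ref{thm:limit}. If $\vl=\vh$, Theorem~\ref{thm:bounds} suffices. Otherwise fix $\vl<w^-<w^+<\vh$. For $w\le w^+$, put
\[
 k(w)=\min\{K\ge0:h^+(K)\ge w\}.
\]
This function is bounded, nondecreasing and left-continuous. It vanishes exactly when $w\le h^+(0)$. If $w\ge h^+(0)$, then $h^+(K)\le w$ for all $K\le k(w)$.

Fix one case of Assumption~\ref{as:reg} that holds, and define a level $w_0<w^-$ and a function $\tilde k\ge k$ as follows.
\begin{enumerate}[label=(\alph*)]
\item Choose $w_0$ strictly between $h^-(0)$ and $\min\{h^+(0),w^-\}$, and $k_0>0$ with $h^-\le w_0$ on $[0,k_0]$. Let $\tilde k(w)=\max\{k(w),k_0\}$ for $w>w_0$, and $\tilde k(w)=0$ otherwise.
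\item Let $w_0=h^+(0)$ and $\tilde k=k$. Here $w_0<w_1<v_C<w^-$.
\end{enumerate}
Since $h^-\le h^+$, in both cases
\begin{equation}\label{eq:below}
 w_0\le w\le w^-,\quad K\le\tilde k(w)\quad\Longrightarrow\quad h^-(K)\le w.
\end{equation}
In case (b), the conclusion also holds for $h^+$.

For $s\le0$, with the convention $1/0=\infty$, define
\begin{align*}
 \Phi_0(s)&=\inf\Big\{w\le w^+:\int_w^{w^+}\frac{d\tau}{k(\tau)}\le-s\Big\},\\
 \Psi_0(s)&=\inf\Big\{w\le w^-:\int_w^{w^-}\frac{d\tau}{\tilde k(\tau)}\le-s\Big\}.
\end{align*}
Each is the inverse of an increasing concave function, extended by a constant if necessary. Both are therefore convex and nondecreasing, with left derivatives $k(\Phi_0)$ and $\tilde k(\Psi_0)$. They satisfy $\Phi_0(0)=w^+$, $\Psi_0(0)=w^-$, $\Phi_0\ge\min\{w^+,h^+(0)\}$ and $\Psi_0\ge w_0$.

Whenever $\Phi_0(s)>w_0$, one has $\Phi_0(s)>\Psi_0(s)$. Otherwise $\Psi_0(s)\ge\Phi_0(s)>w_0$, which gives the contradiction
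\[
 -s\ge\int_{\Phi_0(s)}^{w^+}\frac{d\tau}{k(\tau)}>\int_{\Psi_0(s)}^{w^-}\frac{d\tau}{\tilde k(\tau)}=-s.
\]
In case (a), put $s_1=-\infty$. Here $\inf\Phi_0>w_0$, and $\Psi_0=w_0$ for all sufficiently negative $s$. In case (b), let $s_1<0$ solve $\Phi_0(s_1)=w_1$. In either case, continuity and compactness give
\begin{equation}\label{eq:gap}
 \gamma:=\inf_{s_1\le s\le0}\{\Phi_0(s)-\Psi_0(s)\}>0.
\end{equation}

\subsection{Attainment of both endpoints}

Fix $0<\eps\le\gamma/11$. Choose $M\ge\max\{k(w^+),\tilde k(w^-)\}$ so that $|H^\pm(\mu,M)-v_C|\le\eps$ for all $\mu$. Then choose $\eta>0$ with $3M\eta\le\eps$ and $\eta\le-s_1$.

\emph{The ceiling.} Extend $\Psi_0$ to a convex function $\Psi_1$ on $\R$ by giving it slope $M$ on $s>0$. Put
\[
 \Psi(s)=4\eps+\frac1\eta\int_\eta^{2\eta}\Psi_1(s+t)\,dt,\qquad K_\Psi=\Psi'.
\]
The derivative is Lipschitz, so $\Psi$ is a ceiling. Also,
\begin{equation}\label{eq:sandwich}
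 \Psi_1(s+2\eta)+3\eps\le\Psi(s)\le\Psi_1(s)+5\eps.
\end{equation}
For $s\ge-\eta$, the slope is $M$ and $\Psi\ge v_C+3\eps$, so (C1) holds.

For $s\le-\eta$, convexity bounds $\Psi'(s)$ by the left derivative of $\Psi_1$ at $s+2\eta$. It follows that
\[
 h^-(\Psi'(s))\le\Psi_1(s+2\eta).
\]
This uses \eqref{eq:below} if $s+2\eta\le0$, and $h^-\le\vl<w^-$ otherwise. By Assumption~\ref{as:mono} and the Lipschitz bound, $H^-(\mu,\cdot)\to h^-$ uniformly on $[0,M]$ as $\mu\downarrow0$. Hence, for small $r$, \eqref{eq:sandwich} gives the first inequality of (C2) on $s\le-\eta$. In case (b), the same reasoning with $h^+$ and Lemma~\ref{lem:scores}(i) gives (C1) on $s\le-2\eta$.

\emph{The floor.} Let $\Phi_1=\Phi_0$ on $s_1\le s\le0$, and extend it continuously as follows. Its slope is $k(w^+)$ on $[0,\eta]$, falls linearly to zero on $[\eta,2\eta]$, and is zero thereafter. In case (b), its slope is $M$ on $s\le s_1-\eta$ and falls linearly to $k(w_1)$ on $[s_1-\eta,s_1]$. Put $\Phi=\Phi_1-4\eps$, and let $K_\Phi$ be its left derivative. Since $\Phi(s)+Ms^2/(2\eta)$ is convex, $\Phi$ is a floor.

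Let $I=\{s:s_1-\eta\le s\le\eta\}$. On this set,
\begin{equation}\label{eq:support}
 h^+(K_\Phi(s))\ge\Phi_1(s)-\eps.
\end{equation}
On $s_1\le s\le0$, this follows from the definition of $k$. On $[0,\eta]$, it follows from $h^+(k(w^+))\ge w^+$ and $M\eta\le\eps$. On $[s_1-\eta,s_1]$ in case (b), Assumption~\ref{as:reg} and $h^+(K)\to v_C>w_1$ give $h^+\ge w_1$ on $[k(w_1),\infty)$, while $\Phi_1\le w_1$. Assumption~\ref{as:mono} and \eqref{eq:support} now yield the first inequality of (F2) throughout $I$.

Outside $I$, (F1) holds for small $r$. Indeed, for $s\ge\eta$, Lemma~\ref{lem:scores}(iii) and Assumption~\ref{as:mono} give
\[
 H^-\ge G(k(w^+))-\eps\ge h^+(k(w^+))-\eps\ge w^+-\eps\ge\Phi_1(s)-2\eps.
\]
For $s\le s_1-\eta$ in case (b), the slope is $M$, and $H^-\ge v_C-\eps\ge\Phi_1(s)-\eps$.

\emph{The gap.} The difference $\Phi_1-\Psi_1$ is $M$-Lipschitz. By \eqref{eq:gap} and \eqref{eq:sandwich}, on $I$,
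\[
 \Phi-\Psi\ge\gamma-M\eta-9\eps\ge\eps.
\]
The set $I$ contains every state at which (F2) or (C2) is needed. In case (b), the latter states lie in $[-2\eta,-\eta]$, and $\eta\le-s_1$. Lemma~\ref{lem:comp}(ii) therefore applies and gives
\[
 \liminf_{\delta\to1}\max E_\delta(\mu_0)\ge w^+-4\eps,\qquad
 \limsup_{\delta\to1}\min E_\delta(\mu_0)\le w^-+5\eps.
\]
Let $\eps\downarrow0$, and then $w^+\uparrow\vh$ and $w^-\downarrow\vl$. Since $E_\delta(\mu_0)$ is an interval, Theorem~\ref{thm:bounds} completes the proof. \qed

\section{Monotonicity and binary quality}\label{app:binary}

\subsection{Scores with two actions}

Let $X=\{0,1\}$ and $\ha=1$, with signals independent of $\beta$, and fix $K>0$. Put $\iota(a)=(\pi_1-\pi_0)\cdot\ell_a$. Then $d'(a)=-\iota(a)$, $\iota(1)=0$, and
\[
 \iota'(a)=-\sum_y\frac{(\pi_1(y)-\pi_0(y))^2}{\pi_a(y)}<0.
\]
Thus $u(a,\beta)-Kd(a)$ is strictly concave in $a$. Its derivative is the advantage of action $1$ over action $0$ under the reward $K\ell_a$. Its maximiser $a_K(\beta)$ is continuous in $\beta$ and is enforced by $K\ell$, with score $\Gamma(\beta,K)$. With $\bar a$ as in Section~\ref{sec:binary}, define
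\[
 J(a,\beta)=\bar a\,u(1,\beta)+(1-\bar a)\,u(0,\beta)+K\pi_{\bar a}\cdot\ell_a.
\]

\begin{lemma}\label{lem:J}
The function $J$ is strictly decreasing in $a$. For $a>a_K(\beta)$, it is the highest score of $(a,\beta)$ subject to $g\le K\ell_a$. For $a<a_K(\beta)$, it is the lowest score subject to $g\ge K\ell_a$.
\end{lemma}
\begin{proof}
Writing $\pi_{\bar a}=\pi_a+(\bar a-a)(\pi_1-\pi_0)$ gives $J_a=K(\bar a-a)\iota'(a)<0$. Let $U_x=u(x,\beta)+\pi_x\cdot g$, and choose $y_0$ with $\pi_{\bar a}(y_0)=0$. Then $\pi_1(y_0)<\pi_0(y_0)$.

If $a>a_K(\beta)$, enforcement requires $\sigma=U_1\ge U_0$. Since $\bar a>1$, the constraint $g\le K\ell_a$ gives $\sigma\le\bar aU_1+(1-\bar a)U_0\le J$. At $g=K\ell_a$, action $0$ is strictly better. Lowering $g(y_0)$ until $U_1=U_0$ attains $J$. If $a<a_K(\beta)$, enforcement requires $\sigma=U_0\ge U_1$, and the inequalities reverse. Raising $g(y_0)$ then attains $J$.
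\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:mono}]
In (i), whether $g$ enforces $\alpha$ does not depend on $\beta$, and $\beta$ enters the score only through $R(\beta)$. Raising $\mu$ moves $\mu\ha+(1-\mu)\alpha$ towards $\ha$. The claim follows.

In (ii), continuity permits the restriction to $K>0$. Let $\mu<\mu'$. Take $(a,\beta)$ attaining $H^+(\mu,K)$, and put $\lambda=\mu+(1-\mu)a$.

Suppose first that $\mu'+(1-\mu')a_K(\beta)\ge\lambda$. For $\tau\in[\lambda,1]$, consider the numbers $\mu'+(1-\mu')a_K(\beta')$ with $\beta'\in B(\tau)$ and $u(\cdot,\beta')\ge u(\cdot,\beta)$. They form a nonempty interval, and this correspondence has a closed graph. It has a value at least $\tau$ when $\tau=\lambda$, and at most $\tau$ when $\tau=1$. By connectedness it has a fixed point. The resulting profile $(a_K(\beta'),\beta')$ is $\mu'$-admissible and is enforced by $K\ell$. Its score is $\Gamma(\beta',K)\ge\Gamma(\beta,K)\ge H^+(\mu,K)$.

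Otherwise $a'=(\lambda-\mu')/(1-\mu')$ lies in $(a_K(\beta),a]$. Then $(a',\beta)$ is $\mu'$-admissible, and Lemma~\ref{lem:J} gives it the score $J(a',\beta)\ge J(a,\beta)=H^+(\mu,K)$.

For $H^-$, take $(a',\beta)$ attaining $H^-(\mu',K)$, and put $\lambda=\mu'+(1-\mu')a'$. If $\mu+(1-\mu)a_K(\beta)\le\lambda$, apply the fixed-point argument on $[0,\lambda]$ with $u(\cdot,\beta')\le u(\cdot,\beta)$. It gives a $\mu$-admissible profile with score $\Gamma(\beta',K)\le\Gamma(\beta,K)\le H^-(\mu',K)$. Otherwise $a=(\lambda-\mu)/(1-\mu)$ lies in $[a',a_K(\beta))$, and $(a,\beta)$ is $\mu$-admissible with score $J(a,\beta)\le J(a',\beta)=H^-(\mu',K)$.
\end{proof}

\subsection{Closed forms}

\begin{proof}[Proof of Theorem~\ref{thm:binary}]
Let $0<a<1$. The inequalities $\pi_1\cdot\ell_a>0>\pi_a\cdot\ell_a$ give $0<\omega(a)<1-a$, and $\pi_{1-\omega(a)}\cdot\ell_a=0$ by definition. Enforcement requires $\sigma=U_1=U_0$. Averaging with weights $1-\omega(a)$ and $\omega(a)$ shows that, for every $K$ and every $g\le K\ell_a$,
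\[
 \sigma\le(1-\omega(a))u(1,\beta)+\omega(a)u(0,\beta).
\]
Equality holds for $g=K\ell_a$ with $K=\{u(0,\beta)-u(1,\beta)\}/\iota(a)$. At $a=0$, the score is at most $u(0,\beta)$ by \eqref{eq:up}, and $K=0$, $g=0$ attains this. At $a=1$, the score is at most $v_C$, and $v_C\le\vh$. The objective is upper semicontinuous on the graph of $B$, so its maximum exists.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pc}]
Assumption~\ref{as:mono} follows from Proposition~\ref{prop:mono}(ii). Normalise $u(0,0)=0$. For $0<a<1$, put $K(a)=\{u(0,1)-u(1,1)\}/\iota(a)$, and let $K^*=K(a^*)$. The function $K(a)$ is increasing and unbounded, and $a_{K(a)}(1)=a$. For $K\ge K^*$, the profile $(a_K(1),1)$ is admissible, so $h^+(K)\ge G(K)\ge v_C$.

The static equilibrium shows that $h^-(0)\le0\le h^+(0)$. If Assumption~\ref{as:reg}(a) fails, both numbers are zero. Take any $w_1\in(0,v_C)$, and suppose that $h^+(K)\ge w_1$ at some $K<K^*$, attained by $(a,\beta,g)$. Profiles with $\beta=0$ have nonpositive scores, so $a\ge a^*$. If $a=1$, then $\ell=0$ and the solution is feasible at every $K$. If $a<1$, the profile $(a,1)$ has score $G(K(a))\ge v_C$ at $K(a)\ge K^*$. For fixed $a$, the constraints are convex in $(\beta,K,g,\sigma)$. Combining the two solutions gives $h^+\ge w_1$ on $[K,K(a)]$. In both cases $h^+\ge w_1$ on $[K,\infty)$, which proves (b).

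Now let $u=R\beta-cx$. The function $G$ exceeds $v_C$, by the argument for Corollary~\ref{cor:strict}(i). It is strictly decreasing, because $a_K<1$. For $a^*\le a<1$ and $\beta=1$, the objective in Theorem~\ref{thm:binary} equals $G(K(a))$. Hence $\vh=G(K^*)=R-c+c\omega(a^*)$, which is below $v_M=R-ca^*$.

If $K<K^*$, the profile $(a_K,0)$ is admissible for small $\mu$, so $h^-(K)\le G(K)-R\le0$. Let $K\ge K^*$ and $0<\mu<a^*$. The lowest score with $\beta=1$ is $G(K)$. A response $\beta<1$ requires $a\le a_\mu:=(a^*-\mu)/(1-\mu)<a_K$. By Lemma~\ref{lem:J}, the lowest score of such a profile is $J(a_\mu,0)$. Letting $\mu\downarrow0$ gives
\[
 h^-(K)=\min\{G(K),\ Kj-c\bar a\}\qquad(K\ge K^*).
\]
Here $j>0$, since $\pi_{\bar a}\cdot\ell_a$ decreases strictly to zero at $a=1$. At $K^*$, the reward $K^*\ell_{a^*}$ makes the firm indifferent, so $K^*j-c\bar a=G(K^*)-R$. The two terms therefore cross once, at some $K_*>K^*$, and $\vl=G(K_*)\in(v_C,\vh)$.
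\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:quality}]
For (i), let $\bar\beta\le1$ be the limiting discounted frequency of trust along a subsequence. Theorem~\ref{thm:bounds} gives $R\bar\beta-cF\ge\vl$, which proves the upper bound. Under the strategic type, the conditional expected increment of $\log(1-\mu_t)$ is $\KL(\pi_{a_t}\|\pi_{\lambda_t})$. These increments have expected sum at most $-\log(1-\mu_0)$. By Pinsker's inequality, the discounted mean of $\lambda_t-a_t$ tends to zero. Since $\lambda_t\ge a^*\beta_t$, it follows that $F\ge a^*\bar\beta$, which gives the lower bound.

For (ii), as $q\uparrow1$, the numerator of $\omega(a^*)$ stays bounded and its denominator diverges. As $q\downarrow1/2$, Taylor expansion gives $\omega(a^*)\to(1-a^*)/2$. Moreover, $G(K)\ge G(K^*)-(K-K^*)d(a^*)$ and $(K_*-K^*)j\le R$, so
\[
 \vh-\vl\le R\,d(a^*)/j.
\]
As $q\downarrow1/2$, the term $d(a^*)$ is of order $(2q-1)^2$, while $j=\log\{q/(1-q+a^*(2q-1))\}$ is of order $2q-1$. The difference therefore vanishes.
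\end{proof}

\section{The bound with purchases and stale prices}\label{app:stale}

This appendix proves Proposition~\ref{prop:stale}. Put $r=\rho/\nu$ and fix $\eps>0$. Let $\bar z$ solve $\eps e^{\bar z}=\max p$, and let $\bar\mu<1$ be the corresponding belief.

For $\mu\le\bar\mu$, the continuous nonnegative function $(m-A_S)\ell$ vanishes only where $a=1$ or $\lambda=0$. At those points $pA_S-ca\le v_P$. By compactness there is an $M$ such that
\begin{equation}\label{eq:steep}
 pA_S-ca-M(m-A_S)\ell\le v_P+\eps\qquad\text{whenever }\mu\le\bar\mu.
\end{equation}
Fix $\eta>0$. Let $\Psi=v_P+5\eps$ on $s\le-2\eta$, with derivative rising linearly to $M$ on $[-2\eta,-\eta]$ and equal to $M$ thereafter. Define
\[
 Z(z,p)=rV(z,p)-\Psi(rz)-\eps e^z.
\]
I claim that $Z\le0$ for small $r$. Suppose instead that $Z^*=\sup Z>0$. Choose $\xi\in(0,Z^*)$ with $\xi/r\le\eps/2$ and $\kappa\xi/\rho\le\eps$. Consider a state with $Z>Z^*-\xi$, and write $K=\Psi'(rz)$. Since $rV\le\max p$, this state has $z\le\bar z$. For small $r$, near-maximality gives
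\begin{equation}\label{eq:jump}
 g\le K\ell+\eps e^z(e^\ell-1)/r+\eps,\qquad (\kappa/\nu)(\bar V-V)\le\eps.
\end{equation}
Substitute these bounds and $V_z=Z_z/r+K+\eps e^z/r$ into \eqref{eq:hjb}. The exponential terms cancel because $A_S(e^\ell-1)=A_H-A_S$. Thus
\begin{equation}\label{eq:ode}
 rV+(A_H-A_S)Z_z/r\le Q+2\eps,\qquad Q:=pA_S-ca-K(m-A_S)\ell.
\end{equation}

For small $r$, one has $Q\le v_P+3\eps$. If $rz\ge-\eta$, this follows from \eqref{eq:steep}. If $rz<-\eta$, then $\mu$ and $e^z/r$ are uniformly small. When $a=0$, it follows that $Q\le pA_L(\mu,p)\le v_P+\eps$. When $a>0$, obedience and \eqref{eq:jump} give $K\ell\ge[c/D-p]_+-2\eps$, so $Q\le f(a,\lambda,p)+2\eps\le v_P+3\eps$.

Since $rV\ge Z+v_P+5\eps$ and $0<A_H-A_S\le1$, inequality \eqref{eq:ode} implies
\[
 Z_z\le-r(Z^*-\xi)\quad\text{almost everywhere on }\{Z>Z^*-\xi\}.
\]
Starting in this set and lowering $z$ at a fixed price therefore raises $Z$ without bound, a contradiction. At the initial log-odds $z_0$, it follows that $\limsup rV\le v_P+5\eps+2M\eta+\eps e^{z_0}$. Let $\eta$ and then $\eps$ tend to zero. \qed

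\end{document}
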